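\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Everywhere divergence of random power series]{Everywhere divergence of random power series: the converse of the Dvoretzky--Erd\H{o}s theorem}
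\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(\eps_n)_{n\ge1}$ be independent random signs and let $(a_n)_{n\ge 1}$ be complex numbers whose moduli either decrease or are $O(n^{-\alpha})$ for some $\alpha>0$. We prove that $\sum \eps_na_nz^n$ almost surely has a point of convergence on the unit circle if and only if
\[
\sum_{n\le N}|a_n|^2=o(\log N).
\]
In particular, the sufficient condition for everywhere divergence found by Dvoretzky and Erd\H{o}s in 1959 is also necessary. Replacing $o$ by $O$ gives the criterion for a point with bounded partial sums. For decreasing moduli, we also determine exactly which Borel subsets of the circle contain a point of either kind.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Random power series on the circle}
Write $\T=\R/\Z$, $e(t)=e^{2\pi it}$ and $\N=\{1,2,\dots\}$. Let $a=(a_n)_{n\in\N}$ be a complex sequence and let $(\eps_n)_{n\in\N}$ be independent and uniform on $\{-1,1\}$. This paper concerns the series
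\begin{equation}\label{series}
\sum_{n=1}^\infty \eps_na_ne(nt),\qquad t\in\T,
\end{equation}
and the two random sets
\begin{align*}
\CC(a)&:=\{t\in\T:\text{\eqref{series} converges}\},\\
\BB(a)&:=\{t\in\T:\text{\eqref{series} has bounded partial sums}\}.
\end{align*}
The size of the coefficients will be measured by
\[
V_a(N):=\sum_{n\le N}|a_n|^2
\qquad\text{and, when $a_n\to0$,}\qquad
W_a(r):=\sum_{n:\,|a_n|^2\ge r}|a_n|^2\quad(r>0).
\]

By the work of Paley and Zygmund (see \cite{Kahane}), $\CC(a)$ almost surely has full measure if $\sum|a_n|^2<\infty$, and has measure zero otherwise. Marcus and Pisier \cite{MP} characterized uniform convergence. At the opposite end lies the problem of deciding when \eqref{series} diverges at \emph{every} point. Dvoretzky and Erd\H{o}s \cite{DE} proved that $\CC(a)=\emptyset$ almost surely whenever $|a_n|\ge c_n$, where $c_n>0$ decreases to zero and
\begin{equation}\label{DE}
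\limsup_{n\to\infty}\frac{c_1^2+\dots+c_n^2}{\log(1/c_n)}>0.
\end{equation}
Whether \eqref{DE} can be weakened was left undecided. The condition holds for $c_n=n^{-1/2}$, and Erd\H{o}s \cite{Erdos} asked whether points of convergence exist as soon as $a_n=o(n^{-1/2})$. Michelen and Sawhney \cite{MS} answered this question in 2025: under that hypothesis $\CC(a)$ almost surely has Hausdorff dimension one. To our knowledge, theirs is the strongest result in the converse direction. It leaves a gap even for monotone coefficients, since \eqref{DE} can fail while $\limsup\sqrt n\,c_n=\infty$. Neither theorem applies to a series such as $\sum_{p\text{ prime}}\eps_pp^{-1/2}z^p$.

We show that \eqref{DE} is exactly the right condition, and that for coefficients with any power decay there is a criterion requiring no regularity at all.

Our starting point is the correspondence between random Fourier series and random sums on trees used by Han, Qiu and Wang \cite{HQW}. They identify a Gaussian sum along the rays of the binary tree with a random Walsh series. Its covariance at two rays $\xi,\zeta$ depends only on the generation $|\xi\wedge\zeta|$ at which they split, and the criterion for convergence along all rays is computed from the distribution of this splitting generation. We use the correspondence in the opposite direction, and look for one good ray. The coefficients of \eqref{series} are grouped into generations of variance at most one. For irregular coefficients no actual tree of arcs describes the correlations. Two points of $\T$ still have a splitting generation, namely the last one in which they are noticeably correlated, and its distribution is all that the proof needs.

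A branching picture also underlies \cite{MS}, and bounded rays of tree-indexed random walks were studied by Benjamini and Peres \cite{BP}. We produce the good ray by a weighted second moment argument, in the tradition of Kahane's random measures \cite{Kahane87} and of Lyons' work on percolation on trees \cite{Lyons}.

\subsection{Main results}
Throughout, $\dim$ is Hausdorff dimension, and arcs $I\subset\T$ have positive length $|I|$.

\begin{theorem}\label{thm-main}
Assume that $(|a_n|)$ is non-increasing, or that $a_n=O(n^{-\alpha})$ for some $\alpha>0$. The three statements below are equivalent:
\begin{itemize}
\item[(1)] $\CC(a)\ne\emptyset$ with positive probability;
\item[(2)] almost surely, $\dim(\CC(a)\cap I)=1$ for every arc $I$;
\item[(3)] $V_a(N)=o(\log N)$ as $N\to\infty$.
\end{itemize}
They remain equivalent if $\CC(a)$ is replaced by $\BB(a)$ and $o(\log N)$ by $O(\log N)$. In both versions, $(1)\Longrightarrow(3)$ holds for every complex sequence $a$.
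\end{theorem}

For example, by Mertens' estimate, $\sum_{p}\eps_p(\log p)^bp^{-1/2}z^p$ almost surely converges somewhere on the circle exactly when $b<1/2$. It has bounded partial sums somewhere exactly when $b\le1/2$.

\begin{remark}\label{rem}
The following two complements are proved in the Appendix.
\begin{itemize}
\item[(a)] Power decay cannot be relaxed. For any positive $\alpha_n\to0$ there is a sequence with $|a_n|\le n^{-\alpha_n}$ and $V_a(N)=o(\log N)$ for which $\CC(a)=\emptyset$ almost surely.
\item[(b)] In Theorem \ref{thm-main} the signs may be replaced by i.i.d.\ symmetric complex random variables that have all moments and are not almost surely zero. This covers Gaussian and Steinhaus series.
\end{itemize}
\end{remark}

The existence part of Theorem \ref{thm-main} comes from a result that assumes neither monotonicity nor a rate of decay in $n$.

\begin{theorem}\label{thm-rearr}
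Let $a_n\to0$. If $W_a(r)=o(\log(1/r))$ as $r\to0$, then almost surely $\dim(\CC(a)\cap I)=1$ for every arc $I$. If $W_a(r)=O(\log(1/r))$, the same holds for $\BB(a)$.
\end{theorem}

Let $c_n>0$ decrease to zero. Then $V_c(n)\le W_c(c_n^2)$, and $W_c(r)=V_c(n)$ for the last $n$ with $c_n^2\ge r$. Hence \eqref{DE} fails precisely when $W_c(r)=o(\log(1/r))$. Together with \cite{DE}, Theorem \ref{thm-rearr} therefore gives

\begin{corollary}\label{cor-DE}
Let $|a_n|=c_n>0$ be non-increasing and tend to zero. The series \eqref{series} almost surely diverges at every point if and only if \eqref{DE} holds.
\end{corollary}

If $a_n=o(n^{-1/2})$, then $V_a(N)=o(\log N)$. So Theorem \ref{thm-main} contains

\begin{corollary}[Michelen and Sawhney \cite{MS}]
If $a_n=o(n^{-1/2})$, then $\dim\CC(a)=1$ almost surely.
\end{corollary}

We do not obtain a criterion for completely arbitrary sequences. In that generality, condition (3) is not sufficient, by Remark \ref{rem}(a). The hypothesis of Theorem \ref{thm-rearr} is not necessary, because a Hadamard lacunary power series with coefficients tending to zero always converges somewhere on the circle \cite{Weiss}.

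Our last theorem replaces the circle by an arbitrary Borel set. Given $c_n\to0$ and $\lambda>0$, consider the following condition on a measure $\mu$ on $\T$:
\begin{equation}\label{frost}
\sup_{I\text{ arc}}\ \mu(I)\,e^{\lambda W_c(|I|)}<\infty.
\end{equation}

\begin{theorem}\label{thm-sets}
Let $c_n>0$ be non-increasing and tend to zero, and let $E\subset\T$ be a Borel set.
\begin{itemize}
\item[(1)] If $E$ carries a probability measure satisfying \eqref{frost} for every $\lambda>0$, then $\CC(a)\cap E\ne\emptyset$ almost surely, for each sequence with $|a_n|\le c_n$.
\item[(2)] If $E$ carries no such measure, then $\CC(a)\cap E=\emptyset$ almost surely, for each sequence with $|a_n|\ge c_n$.
\end{itemize}
The same dichotomy holds for $\BB(a)$, with ``some $\lambda>0$'' in place of ``every $\lambda>0$''.
\end{theorem}

\begin{corollary}\label{cor-dim}
Let $|a_n|\le c_n$, with $c$ as in Theorem \ref{thm-sets}, and suppose that \eqref{DE} fails. For each Borel set $E$ with $\dim E>0$, almost surely $\dim(\CC(a)\cap E)=\dim E$.
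\end{corollary}

\section{The case of tree-like correlations}

The letter $C$ denotes numerical constants that may change from line to line. For $A\subset\N$ we put $v(A):=\sum_{n\in A}|a_n|^2$. For finitely many complex numbers $b_n$, expansion of the fourth power and Doob's inequality give
\begin{equation}\label{fourth}
\E\Big|\sum_n\eps_nb_n\Big|^4\le3\Big(\sum_n|b_n|^2\Big)^2,\qquad
\E\max_M\Big|\sum_{n\le M}\eps_nb_n\Big|^4\le10\Big(\sum_n|b_n|^2\Big)^2.
\end{equation}

\subsection{A change of measure on one block}
We first construct a bounded density that steers a block of the series to a prescribed disc, and we compare two such densities.

Call $u=(u_1,\dots,u_N)\in\C^N$ \emph{$\eta$-admissible} if
\[
\max_n|u_n|\le\eta,\qquad \frac12\le\sum_n|u_n|^2\le2,\qquad\Big|\sum_nu_n^2\Big|\le\frac14.
\]
For $u,u'\in\C^N$ define
\[
\rho(u,u'):=\max_{M\le N}\Big(\Big|\sum_{n\le M}u_n\overline{u_n'}\Big|+\Big|\sum_{n\le M}u_nu_n'\Big|\Big).
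\]

\begin{lemma}\label{lem-block}
There are numerical constants $\eta_0,C_0>0$ with the following property. Let $0<\eta\le\eta_0$ and $N\in\N$. To each $\eta$-admissible $u\in\C^N$ and each $y\in\C$ with $|y|\le3$ one can assign a function $F_{u,y}:\{-1,1\}^N\to[0,C_0]$, Borel in $(u,y)$, so that:
\begin{itemize}
\item[(a)] $\E F_{u,y}(\eps)=1$;
\item[(b)] if $F_{u,y}(\eps)>0$, then
\[
\Big|y+\sum_{n\le N}\eps_nu_n\Big|\le1\quad\text{and}\quad\max_{M\le N}\Big|\sum_{n\le M}\eps_nu_n\Big|\le C_0;
\]
\item[(c)] for any two such pairs $(u,y)$ and $(u',y')$,
\[
\E\big[F_{u,y}(\eps)F_{u',y'}(\eps)\big]\le\exp\big(C_0\rho(u,u')+C_0\sqrt\eta\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Write $S_M(x)=\sum_{n\le M}x_nu_n$ for $x\in\R^N$. The covariance matrix of $S_N(\eps)\in\R^2$ has eigenvalues $\frac12(\sum|u_n|^2\pm|\sum u_n^2|)$, which lie in $[1/8,9/8]$. It follows that there are $q,\eta_0\in(0,1)$ such that
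\begin{equation}\label{clt}
\PP\big(|y+S_N(\eps)|<1/2\big)\ge3q
\end{equation}
for all $\eta_0$-admissible $u$ and all $|y|\le3$. Otherwise there would be a sequence of pairs $(u,y)$ along which both $\max|u_n|$ and this probability tend to zero. Along a subsequence, $y$ and the covariance matrix converge. By Lindeberg's theorem $y+S_N(\eps)$ then tends in law to a non-degenerate Gaussian vector, which charges every open disc. This is a contradiction.

Decrease $\eta_0$ so that $40\eta_0^2\le q$, and put $R=\sqrt{2/q}$. Kolmogorov's inequality gives
\begin{equation}\label{kolm}
\PP\big(\max_M|S_M(\eps)|>R\big)\le q.
\end{equation}

\emph{Construction.} Choose $0=M_0<M_1<\dots<M_m=N$ greedily, so that the sum of $|u_n|^2$ over each piece $(M_{l-1},M_l]$ is at most $2\eta^2$, and is at least $\eta^2$ except possibly for the last piece. Then $m\le3\eta^{-2}$. Let $H$ be the event that $|S_M(\eps)-S_{M_{l-1}}(\eps)|\le1$ for all $l$ and all $M\in(M_{l-1},M_l]$. By \eqref{fourth},
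\begin{equation}\label{H}
\PP(H^c)\le40\eta^2\le q.
\end{equation}

Let $\ell_1,\dots,\ell_{4m}$ be the linear forms $\pm\operatorname{Re}S_{M_l}$, $\pm\operatorname{Im}S_{M_l}$, $1\le l\le m$. We use the usual smooth maximum (as in \cite{Chatterjee}, for instance):
\[
h:=\frac1\kappa\log\sum_{i=1}^{4m}e^{\kappa\ell_i},\qquad\kappa:=\log(12\eta^{-2}).
\]
It satisfies $\max_i\ell_i\le h\le\max_i\ell_i+1$. Fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,R+1]$ and to $0$ on $[R+2,\infty)$. Fix a smooth $\varphi:\C\to[0,1]$ equal to $1$ on $\{|z|\le1/2\}$ and to $0$ on $\{|z|\ge1\}$. Set
\[
\Phi(x):=\chi(h(x))\,\varphi(y+S_N(x)),\qquad F_{u,y}:=\frac{\Phi\mathbf 1_H}{\E[\Phi\mathbf 1_H]}.
\]
By \eqref{clt}, \eqref{kolm} and \eqref{H}, the denominator is at least $q$. So $F_{u,y}\le1/q$ and (a) holds. Where $F_{u,y}>0$ we have $|y+S_N|\le1$ and $|S_{M_l}|\le2(R+2)$ for all $l$, and hence $|S_M|\le2R+5$ for all $M$. This is (b).

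\emph{Proof of} (c). Primes will refer to the pair $(u',y')$. The gradient of $h$ is a convex combination of the vectors $\nabla\ell_i$, and $\operatorname{Re}S_N$, $\operatorname{Im}S_N$ are among the $\ell_i$. Thus, at every point, $\nabla\Phi=\sum_i\beta_i\nabla\ell_i$ with $\sum_i|\beta_i|\le C$. Up to sign, $\langle\nabla\ell_i,\nabla\ell'_{i'}\rangle$ is the sum over an initial segment of the products of a real or imaginary part of $u_n$ with a real or imaginary part of $u'_n$. Its modulus is therefore at most $\rho(u,u')$, and
\begin{equation}\label{grad}
|\langle\nabla\Phi(x),\nabla\Phi'(x')\rangle|\le C\rho(u,u')\qquad\text{for all }x,x'\in\R^N.
\end{equation}

Next, $|\partial_nh|\le|u_n|$ and $|\partial_n^2h|\le\kappa|u_n|^2$. Hence $|\partial_n\Phi|\le C|u_n|$ and $|\partial_n^2\Phi|\le C\kappa|u_n|^2$. On $\{-1,1\}^N$ let $D_nf=\frac12(f|_{x_n=1}-f|_{x_n=-1})$. Since $D_n\Phi$ is the average of $\partial_n\Phi$ over $x_n\in[-1,1]$,
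\[
|D_n\Phi|\le C|u_n|,\qquad|D_n\Phi-\partial_n\Phi|\le C\kappa|u_n|^2.
\]
We have $\sum_n(|u_n|^2|u_n'|+|u_n||u_n'|^2)\le4\eta$. So \eqref{grad} yields
\begin{equation}\label{discrete}
\Big|\sum_nD_n\Phi(x)D_n\Phi'(x')\Big|\le C\rho(u,u')+C\kappa\eta,\qquad x,x'\in\{-1,1\}^N.
\end{equation}

For $0\le\tau\le1$, let $\eps^\tau$ be obtained from $\eps$ by keeping each coordinate with probability $\tau$ and resampling it otherwise, independently. In terms of Walsh coefficients,
\[
\sum_n\E\big[D_n\Phi(\eps)D_n\Phi'(\eps^\tau)\big]=\sum_{A\ne\emptyset}|A|\,\tau^{|A|-1}\,\widehat\Phi(A)\widehat{\Phi'}(A).
\]
The integral of the right side over $\tau\in[0,1]$ is $\Cov(\Phi,\Phi')$. Hence $|\Cov(\Phi,\Phi')|$ is bounded by the right side of \eqref{discrete}. By \eqref{H}, inserting $\mathbf 1_H$ and $\mathbf 1_{H'}$ changes the covariance by at most $C\eta^2$. Therefore
\[
\E[F_{u,y}F_{u',y'}]\le1+Cq^{-2}\big(\rho(u,u')+\kappa\eta+\eta^2\big).
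\]
Since $\kappa\eta\le C\sqrt\eta$, this proves (c).
\end{proof}

\subsection{Generations and points of convergence}
Let $\mu$ be a Borel probability measure on $\T$, with Fourier coefficients $\widehat\mu(n)$. Its $d$-energy is $\EE_d(\mu)=\iint\operatorname{dist}(s,t)^{-d}\,d\mu(s)d\mu(t)$, where the kernel is identically $1$ if $d=0$. A set that carries a non-zero measure of finite $d$-energy has dimension at least $d$; see \cite[Chapter 8]{Mattila}.

A \emph{system of generations} for $a$ is a sequence $(\Lambda_k)_{k\in\N}$ of disjoint finite subsets of $\N$ such that $v(\Lambda_k)\le1$ for all $k$, and such that all but finitely many $n$ with $a_n\ne0$ lie in $\bigcup_k\Lambda_k$. The sets $\Lambda_k$ need not be intervals and may be interlaced in any way. Put
\begin{equation}\label{gamma}
\gamma_k:=\sup_{l\in\Z}\sum_{n\in\Lambda_k}|a_n|^2\max\big\{|\widehat\mu(n-l)|,\,|\widehat\mu(2n-2l)|\big\}.
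\end{equation}
Taking $l=n$ shows that $|a_n|^2\le\gamma_k$ for $n\in\Lambda_k$. If $|b_n|\le|a_n|^2$, then expanding the squares and using $v(\Lambda_k)\le1$ gives
\begin{equation}\label{L2}
\begin{split}
\iint\Big|\sum_{n\in\Lambda_k}b_ne(n(s\pm t))\Big|^2d\mu(s)d\mu(t)&\le\gamma_k,\\
\int\Big|\sum_{n\in\Lambda_k}b_ne(2nt)\Big|^2d\mu(t)&\le\gamma_k.
\end{split}
\end{equation}

We measure the correlation of $s$ and $t$ in generation $k$ by
\[
R_k(s,t):=\max_B\Big(\Big|\sum_{n\in B\cap\Lambda_k}|a_n|^2e(n(s-t))\Big|+\Big|\sum_{n\in B\cap\Lambda_k}a_n^2e(n(s+t))\Big|\Big),
\]
where $B$ runs over intervals of integers. The \emph{splitting generation} of $s$ and $t$, our substitute for $|\xi\wedge\zeta|$, is
\[
K(s,t):=\sup\{k\in\N:R_k(s,t)>8k^{-10}\},\qquad\sup\emptyset:=0.
\]

\begin{lemma}\label{lem-split}
For each $k\in\N$, we have $(\mu\otimes\mu)\{R_k>8k^{-10}\}\le2k^{30}\gamma_k$.
\end{lemma}

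\begin{proof}
For $1\le i\le k^{10}$, let $D_i$ be the longest initial segment of $\Lambda_k$ with $v(D_i)\le ik^{-10}$. Every initial segment $D$ of $\Lambda_k$ is contained in some $D_i$ with $v(D_i\setminus D)\le k^{-10}$. Consider the $2k^{10}$ sums
\[
\sum_{n\in D_i}|a_n|^2e(n(s-t)),\qquad\sum_{n\in D_i}a_n^2e(n(s+t)).
\]
If all have modulus at most $k^{-10}$, then the corresponding sums over any initial segment have modulus at most $2k^{-10}$, and so $R_k(s,t)\le8k^{-10}$. By \eqref{L2} and Chebyshev's inequality, each of the sums exceeds $k^{-10}$ in modulus on a set of measure at most $k^{20}\gamma_k$.
\end{proof}

All our existence statements follow from the next proposition.

\begin{proposition}\label{prop}
Let $(\Lambda_k)$ be a system of generations for $a$, and let $E$ be a Borel set with $\mu(E)>0$.
\begin{itemize}
\item[(i)] If $\gamma_k^{1/k}\to0$, then $\CC(a)\cap E\ne\emptyset$ almost surely. If moreover $\EE_d(\mu)<\infty$ for some $d>0$, then $\dim(\CC(a)\cap E)\ge d$ almost surely.
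\item[(ii)] If $\limsup_k\gamma_k^{1/k}<1$, the same conclusions hold for $\BB(a)$.
\end{itemize}
\end{proposition}

\begin{proof}
If $\sum|a_n|^2<\infty$, the series converges almost surely at each fixed point. Then $\mu(\CC(a))=1$ almost surely by Fubini's theorem, and the conclusions follow. Assume from now on that $\sum|a_n|^2=\infty$. Replacing finitely many coefficients by zero does not affect $\CC(a)$ or $\BB(a)$. So we may assume that $a$ vanishes outside $\bigcup\Lambda_k$ and that $\gamma_k\le k^{-10}$ for all $k$.

For the first conclusion take $d'=0$ and $p=1$. For the second take any $d'\in(0,d)$ and $p=d/(d-d')$. Let $\Omega_0$ be the event that $\CC(a)\cap E$ (in case (ii), $\BB(a)\cap E$) carries a probability measure of finite $d'$-energy. This event is the projection of a Borel set of pairs (sign sequence, measure). It is thus analytic, and so measurable for the completed law of the signs \cite[Theorem 21.10]{Kechris}. It is also invariant under changing finitely many signs. By the zero-one law, it suffices to prove $\PP(\Omega_0)>0$.

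Choose a non-decreasing $g:\N\to(0,\infty)$ with $g(k)\le k$ and
\begin{equation}\label{g}
\sum_kk^{30}\gamma_k\exp\big(2pC_0\,k\,g(k)\big)<\infty.
\end{equation}
In case (ii) we take for $g$ a small constant. In case (i) we take $g(k)=\min\{k,1+\sqrt{\omega_k}\}$, where $\omega_k=\inf_{l\ge k}l^{-1}\log(1/\gamma_l)$. Then $\gamma_k\le e^{-k\omega_k}$ and $\omega_k\to\infty$, so that \eqref{g} holds and $g(k)\to\infty$.

\medskip
\emph{Step 1: blocks.} Put
\[
\Delta(n):=\max\{1/g(k):\Lambda_k\cap[n,\infty)\ne\emptyset\}.
\]
Start with $n_1=1$ and $\delta_1=\Delta(1)$. Given $n_j$ and $\delta_j$, let $B_j=[n_j,n_{j+1})$ be the shortest interval of integers starting at $n_j$ with $v(B_j)\ge\delta_j$, and let
\[
\delta_{j+1}:=\max\{\delta_j/2,\ \Delta(n_{j+1})\}.
\]
Then $\delta_j/2\le\delta_{j+1}\le\delta_j$. In case (i) we have $\Delta(n)\to0$, because the $\Lambda_k$ are finite, and so $\delta_j\to0$. Since $\delta_j\ge\Delta(n_j)$,
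\begin{equation}\label{delta}
1/\delta_j\le g(k)\le k\qquad\text{whenever }B_j\cap\Lambda_k\ne\emptyset.
\end{equation}
In particular $|a_n|^2\le k^{-10}\le\delta_j$ for $n\in B_j\cap\Lambda_k$. Therefore $\delta_j\le v(B_j)\le2\delta_j$.

\medskip
\emph{Step 2: active and passive indices.} A generation may be spread thinly over very many blocks. We do not use such thin parts for steering. Set $w_{jk}:=v(B_j\cap\Lambda_k)/\delta_j$. By \eqref{delta},
\begin{equation}\label{w}
\sum_jw_{jk}\le g(k)\le k.
\end{equation}
Write $j\sim k$ if $w_{jk}\ge k^{-6}$. For each $k$ there are at most $k^7$ indices $j\sim k$. Let
\[
A_j:=\bigcup_{k:\,j\sim k}(B_j\cap\Lambda_k),\qquad\nu_j:=v(B_j\setminus A_j)/\delta_j.
\]
We call the indices in $\bigcup_jA_j$ \emph{active} and all others \emph{passive}. By Cauchy--Schwarz,
\[
\nu_j^2\le2\sum_{k:\,j\not\sim k}k^2w_{jk}^2\le2\sum_kk^{-4}w_{jk},
\]
so \eqref{w} gives $\sum_j\nu_j^2<\infty$.

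Let $P_j(t)=\sum_{n\in B_j\setminus A_j}\eps_na_ne(nt)$, and let $P_j^*(t)$ be the largest modulus of a partial sum of $P_j(t)$. By \eqref{fourth}, $\PP(P_j^*(t)>\sqrt{\delta_j})\le10\nu_j^2$. By the Borel--Cantelli lemma and Fubini's theorem, almost every choice of the passive signs has the following property:
\begin{equation}\label{passive}
\text{for $\mu$-almost every $t$,}\quad P_j^*(t)\le\sqrt{\delta_j}\quad\text{for all large }j.
\end{equation}
Fix such a choice. From now on $\PP$ and $\E$ refer to the active signs only. By Fubini's theorem, it is enough to show that $\Omega_0$ has positive probability in this sense.

\medskip
\emph{Step 3: admissibility.} Define
\[
u^j(t):=\big(a_ne(nt)/\sqrt{\delta_j}\big)_{n\in A_j},\qquad\eta_j:=\max_{n\in A_j}|a_n|/\sqrt{\delta_j},
\]
with coordinates in increasing order of $n$, and with $\eta_j=0$ if $A_j$ is empty. The numbers $\gamma_k$ decay at least exponentially. Using \eqref{delta}, the bound on the number of $j\sim k$, and the second inequality in \eqref{L2}, we get
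\begin{gather}
\sum_j\sqrt{\eta_j}\le\sum_kk^7(k\gamma_k)^{1/4}<\infty,\label{eta}\\
\sum_j\int\Big|\sum_{n\in A_j}u^j_n(t)^2\Big|\,d\mu(t)\le\sum_kk^8\sqrt{\gamma_k}<\infty.\notag
\end{gather}
Also $1-\nu_j\le\sum_n|u_n^j(t)|^2\le2$, and $\nu_j\to0$. Combining these facts with \eqref{passive} and the inner regularity of $\mu$, we find $J\ge2$ and a compact set $E_0\subset E$ with $\mu(E_0)>0$ such that, for all $j\ge J$ and $t\in E_0$,
\[
0<\eta_j\le\eta_0,\qquad u^j(t)\text{ is $\eta_j$-admissible},\qquad P_j^*(t)\le\sqrt{\delta_j}.
\]

\medskip
\emph{Step 4: the total correlation.} Let $\Psi(s,t):=\sum_{j\ge J}\rho(u^j(s),u^j(t))$. An initial segment of $A_j$ is the union, over those $k$ with $j\sim k$, of the sets $B\cap\Lambda_k$, for some interval $B\subset B_j$. Hence, by \eqref{delta},
\[
\rho(u^j(s),u^j(t))\le\sum_{k:\,j\sim k}\min\{2w_{jk},\ kR_k(s,t)\}.
\]
We sum over $j$, using the first bound for $k\le K=K(s,t)$ and the second for $k>K$. With $g(0):=0$, this gives
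\[
\Psi(s,t)\le\sum_k\min\{2g(k),\ k^8R_k(s,t)\}\le2Kg(K)+14.
\]
By Lemma \ref{lem-split}, $K$ is finite $\mu\otimes\mu$-almost everywhere, and $(\mu\otimes\mu)\{K=k\}\le2k^{30}\gamma_k$ for $k\ge1$. So \eqref{g} implies
\begin{equation}\label{Psi}
\iint e^{pC_0\Psi(s,t)}\,d\mu(s)d\mu(t)<\infty.
\end{equation}

\medskip
\emph{Step 5: the martingale.} For $t\in E_0$ put $Y_{J-1}(t)=0$ and $Q_{J-1}(t)=1$. For $j\ge J$ put
\[
Y_j(t):=\sum_{n_J\le n<n_{j+1}}\eps_na_ne(nt),\qquad y_j(t):=\frac{Y_{j-1}(t)+P_j(t)}{\sqrt{\delta_j}}.
\]
Set $Q_j(t)=0$ if $Q_{j-1}(t)=0$. Otherwise apply Lemma \ref{lem-block} with $\eta=\eta_j$ and set
\[
Q_j(t):=Q_{j-1}(t)\,F_{u^j(t),\,y_j(t)}\big((\eps_n)_{n\in A_j}\big).
\]
To see that this is well defined, we check by induction that $Q_j(t)>0$ implies $|Y_j(t)|\le\sqrt{\delta_j}$. If this holds for $j-1$ and $Q_{j-1}(t)>0$, then $|y_j(t)|\le\sqrt2+1<3$. So the lemma applies, and its part (b) gives the claim for $j$.

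Part (b) also shows that $Q_j$ vanishes outside the compact set
\[
G_j:=\Big\{t\in E_0:\Big|\sum_{n=n_J}^N\eps_na_ne(nt)\Big|\le(C_0+3)\sqrt{\delta_i}\ \text{ for }J\le i\le j,\ N\in B_i\Big\}.
\]
The sets $G_j$ decrease. Their intersection $G$ lies in $\BB(a)\cap E$. In case (i) it lies in $\CC(a)\cap E$, since $\delta_i\to0$.

The variable $y_j(t)$ depends only on the signs in $A_J,\dots,A_{j-1}$. Conditioning on these signs, we see from part (a) that $(Q_j(t))_j$ is a martingale of mean one. In the same way, part (c) and \eqref{eta} give a finite constant $C_1$, independent of $j,s,t$, with
\[
\E[Q_j(s)Q_j(t)]\le C_1e^{C_0\Psi(s,t)}.
\]
Let $\mu_j$ be the measure $Q_j\,d\mu$ on $E_0$. By \eqref{Psi}, its total mass is an $L^2$-bounded martingale with mean $\mu(E_0)>0$. So the mass has a positive limit with positive probability.

Moreover $\sup_j\E\,\EE_{d'}(\mu_j)<\infty$. For $d'=0$ this is the $L^2$ bound. For $d'>0$, H\"older's inequality gives
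\[
\E\,\EE_{d'}(\mu_j)\le C_1\,\EE_d(\mu)^{d'/d}\Big(\iint e^{pC_0\Psi}\,d\mu\,d\mu\Big)^{1/p}.
\]
By Fatou's lemma, $\liminf_j\EE_{d'}(\mu_j)<\infty$ almost surely. Hence, with positive probability, a subsequence of $(\mu_j)$ with bounded $d'$-energies converges weakly to a non-zero measure. This measure is carried by $G$, and its $d'$-energy is finite by lower semicontinuity. Thus $\PP(\Omega_0)>0$.
\end{proof}

\section{General coefficients and general sets}

We first prove the estimates that give divergence. We then deduce the existence statements from Proposition \ref{prop} by choosing suitable generations.

\subsection{Estimates for divergence}
The argument here is a first moment bound over short arcs, of the kind introduced in \cite{DE}.

\begin{lemma}\label{lem-div}
Let $B_1,\dots,B_m\subset\N$ be disjoint intervals, each with at most $L$ elements and with $v(B_i)\ge\delta>0$. For every arc $I$,
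\[
\PP\Big(\exists t\in I:\ \Big|\sum_{n\in B_i}\eps_na_ne(nt)\Big|\le\frac{\sqrt\delta}4\ \text{ for all }i\Big)\le(1+1000L|I|)\,e^{-m/8}.
\]
\end{lemma}

\begin{proof}
Cover $I$ by at most $1+1000L|I|$ arcs of length at most $1/(1000L)$. Let $I'$ be one of them and fix $t_0\in I'$. For $B=B_i$ put $\sigma^2=v(B)$ and $f(t)=\sum_{n\in B}\eps_na_ne((n-\min B)t)$. By \eqref{fourth} and the Paley--Zygmund inequality, $\PP(|f(t_0)|\ge\sigma/2)\ge3/16$. Since $\E|f'(t)|\le2\pi L\sigma$, Markov's inequality gives
\[
\PP\Big(\int_{I'}|f'|\ge\sigma/4\Big)\le\frac{8\pi}{1000}<\frac1{16}.
\]
So with probability at least $1/8$ we have $|f|>\sigma/4\ge\sqrt\delta/4$ throughout $I'$. The blocks are independent and $7/8\le e^{-1/8}$. A union bound over the arcs finishes the proof.
\end{proof}

For $\delta>0$ and $m\in\N$ define the closed random set
\[
\CC_{\delta,m}:=\Big\{t:\Big|\sum_{n\in B}\eps_na_ne(nt)\Big|\le\frac{\sqrt\delta}4\ \text{ for all finite intervals }B\subset[m,\infty)\Big\}.
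\]
These sets increase with $\delta$ and with $m$, and
\begin{equation}\label{decomp}
\CC(a)=\bigcap_{\delta>0}\bigcup_m\CC_{\delta,m},\qquad\BB(a)=\bigcup_{\delta>0}\CC_{\delta,1}.
\end{equation}

\begin{lemma}\label{lem-hit}
Fix $a$, $\delta$ and $m$. There is a constant $C_2$ such that
\begin{equation}\label{hit1}
\PP(\CC_{\delta,m}\ne\emptyset)\le C_2N\exp\Big(-\frac{V_a(N)}{16\delta}\Big)\qquad\text{for all }N\in\N.
\end{equation}
If $|a_n|\ge c_n$, where $c_n>0$ is non-increasing and tends to zero, there is a constant $C_3$ such that
\begin{equation}\label{hit2}
\PP(\CC_{\delta,m}\cap I\ne\emptyset)\le C_3\exp\Big(-\frac{W_c(|I|)}{16\delta}\Big)\qquad\text{for all arcs }I.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $|a_n|^2\le\delta$ for all $n\ge m$, since otherwise $\CC_{\delta,m}$ is empty. Then $[m,N]$ contains at least $(V_a(N)-V_a(m))/(2\delta)-1$ disjoint intervals $B$ with $\delta\le v(B)\le2\delta$. Lemma \ref{lem-div} with $L=N$ and $I=\T$ gives \eqref{hit1}.

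Similarly, the interval $\{n\ge m:c_n^2\ge|I|\}$ contains at least $(W_c(|I|)-V_c(m))/(2\delta)-1$ disjoint intervals $B$ with $\delta\le\sum_{n\in B}c_n^2\le2\delta$. Each has $v(B)\ge\delta$ and at most $L=2\delta/|I|$ elements. Since $L|I|=2\delta$, Lemma \ref{lem-div} gives \eqref{hit2}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm-main}, \ref{thm-rearr} and \ref{thm-sets}}

\begin{proof}[Proof of Theorem \ref{thm-rearr}]
If $\sum|a_n|^2<\infty$, then $\CC(a)$ almost surely has full measure. Otherwise, list the indices with $0<|a_n|^2\le1/2$ in order of non-increasing $|a_n|$. Cut this list into consecutive groups $\Lambda_k$ with $1/2\le v(\Lambda_k)\le1$. Let $\mu$ be Lebesgue measure. Then $\gamma_k=\max_{n\in\Lambda_k}|a_n|^2$ tends to zero, and
\[
W_a(\gamma_k)\ge v(\Lambda_1)+\dots+v(\Lambda_{k-1})\ge(k-1)/2.
\]
So $W_a(r)=o(\log(1/r))$ gives $\gamma_k^{1/k}\to0$, and $W_a(r)=O(\log(1/r))$ gives $\limsup\gamma_k^{1/k}<1$. Apply Proposition \ref{prop} to all arcs with rational endpoints and all rational $d\in(0,1)$.
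\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
$(2)\Longrightarrow(1)$ is immediate.

$(1)\Longrightarrow(3)$. Suppose $\PP(\CC(a)\ne\emptyset)>0$. By \eqref{decomp}, for every $\delta>0$ there is $m$ with $\PP(\CC_{\delta,m}\ne\emptyset)>0$. Then \eqref{hit1} forces
\[
\limsup_{N\to\infty}\frac{V_a(N)}{\log N}\le16\delta.
\]
If only $\PP(\BB(a)\ne\emptyset)>0$, the same bound holds for some $\delta$. No hypothesis on $a$ was used.

$(3)\Longrightarrow(2)$. If $(|a_n|)$ is non-increasing, then $n|a_n|^2\le V_a(n)=O(\log n)$. So under either hypothesis $a_n=O(n^{-\alpha})$ for some $\alpha>0$. For small $r$, the inequality $|a_n|^2\ge r$ then implies $n\le r^{-1/\alpha}$. Hence $W_a(r)\le V_a(r^{-1/\alpha})$, and Theorem \ref{thm-rearr} applies in both versions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sets}]
(1) If $\sum c_n^2<\infty$, the series converges almost surely at any fixed point of $E$. Otherwise, cut $\{n:c_n^2\le1/2\}$ into consecutive intervals $\Lambda_k$ with $1/2\le\sum_{n\in\Lambda_k}c_n^2\le1$. These form a system of generations for $a$. Let $\mu$ be a probability measure on $E$ that satisfies \eqref{frost} for a given $\lambda$. We claim that
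\begin{equation}\label{claim}
\limsup_{k\to\infty}\gamma_k^{1/k}\le e^{-\lambda/4}.
\end{equation}
Both versions of (1) follow from \eqref{claim} and Proposition \ref{prop}.

Put $\mu^*(r)=\sup_{|I|\le r}\mu(I)$. For $L\in\N$, the Fej\'er kernel
\[
\mathcal K(x)=\sum_{|n|<2L}\Big(1-\frac{|n|}{2L}\Big)e(nx)
\]
satisfies $0\le\mathcal K(x)\le CL/(1+L\operatorname{dist}(x,0))^2$. Hence, for every $n_0\in\Z$,
\begin{equation}\label{fejer}
\begin{split}
\sum_{|n|\le L}|\widehat\mu(n_0+n)|^2&\le2\sum_{|n|<2L}\Big(1-\frac{|n|}{2L}\Big)|\widehat\mu(n_0+n)|^2\\
&\le2\iint\mathcal K(s-t)\,d\mu(s)d\mu(t)\le CL\,\mu^*(1/L).
\end{split}
\end{equation}
Let $r_k=\max_{n\in\Lambda_k}c_n^2$ and $L=\lceil1/r_k\rceil$. Cut $\Lambda_k$ into consecutive intervals $T_0,T_1,\dots$ of $L$ integers each, the last possibly shorter. By monotonicity, $L\max_{T_i}c_n^2\le\sum_{T_{i-1}}c_n^2$ for $i\ge1$. Therefore
\[
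\sum_iL\max_{n\in T_i}c_n^2\le Lr_k+1\le3.
\]
As $n$ runs over $T_i$, each of $n-l$ and $2n-2l$ takes distinct values in an interval of at most $2L$ integers. Applying Cauchy--Schwarz in \eqref{gamma}, and then \eqref{fejer} on each $T_i$, we obtain
\[
\gamma_k^2\le\sup_l\sum_{n\in\Lambda_k}c_n^2\big(|\widehat\mu(n-l)|^2+|\widehat\mu(2n-2l)|^2\big)\le C\mu^*(r_k).
\]
Finally $W_c(r_k)\ge(k-1)/2$, so \eqref{frost} gives $\mu^*(r_k)=O(e^{-\lambda k/2})$. This proves \eqref{claim}.

(2) Let $|a_n|\ge c_n$, and suppose that the event $\Omega_1=\{\CC(a)\cap E\ne\emptyset\}$ has positive probability. The set of pairs $(\eps,t)$ with $t\in\CC(a)\cap E$ is Borel. By the Jankov--von Neumann theorem \cite[Theorem 18.1]{Kechris}, there is a universally measurable map $\theta:\Omega_1\to\T$ with $\theta\in\CC(a)\cap E$. By \eqref{decomp} we can choose integers $m_i$ with
\[
\PP\big(\Omega_1\cap\{\theta\notin\CC_{1/i,m_i}\}\big)\le2^{-i-1}\PP(\Omega_1),\qquad i\in\N.
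\]
Then $\Omega_2=\Omega_1\cap\{\theta\in\CC_{1/i,m_i}\text{ for all }i\}$ has positive probability. Let $\mu$ be the law of $\theta$ given $\Omega_2$. It is carried by $E$, and for every $i$ and every arc $I$,
\[
\mu(I)\le\frac{\PP(\CC_{1/i,m_i}\cap I\ne\emptyset)}{\PP(\Omega_2)}.
\]
By \eqref{hit2}, $\mu$ satisfies \eqref{frost} with $\lambda=i/16$ for every $i$, hence with every $\lambda>0$. This contradicts the hypothesis of (2).

For $\BB(a)$, select $\theta\in\BB(a)\cap E$ in the same way. Choose $\delta$ such that $\{\theta\in\CC_{\delta,1}\}$ has positive probability. The law of $\theta$ given this event satisfies \eqref{frost} with $\lambda=1/(16\delta)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-dim}]
Let $0<d<d_1<\dim E$. By Frostman's lemma \cite[Theorem 8.8]{Mattila}, $E$ carries a probability measure with $\mu(I)=O(|I|^{d_1})$. Then $\EE_d(\mu)<\infty$. Since $W_c(r)=o(\log(1/r))$, condition \eqref{frost} holds for every $\lambda$. If $\sum c_n^2=\infty$, then \eqref{claim} and Proposition \ref{prop} give $\dim(\CC(a)\cap E)\ge d$ almost surely. If $\sum c_n^2<\infty$, the same bound holds because $\mu(\CC(a))=1$ almost surely. Let $d$ increase to $\dim E$.
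\end{proof}

\section{Appendix: Proof of the assertions in Remark \ref{rem}}

(a) Take integers $M_j$ with $M_1$ large and $M_{j+1}>M_j^2$. Put
\[
\beta_j:=6\sup_{n\ge M_j}\alpha_n+(\log M_j)^{-1/2},\qquad N_j:=\lceil M_j^{\beta_j}\rceil.
\]
Then $N_j\to\infty$ and $\log N_j=o(\log M_j)$. If $M_1$ is large enough, then $100\le N_j\le M_j$ for all $j$. Define
\[
a_n:=\Big(\frac{\log N_j}{N_j}\Big)^{1/2}\quad\text{if }n=iM_j\text{ with }1\le i\le N_j,
\]
and $a_n:=0$ for all other $n$. For $n=iM_j$ as above we have $n\le M_j^2$, so
\[
a_n\le N_j^{-1/3}\le n^{-\beta_j/6}\le n^{-\alpha_n}.
\]
The numbers $\log M_j$ grow at least geometrically. Hence, for $M_j\le N<M_{j+1}$,
\[
V_a(N)\le\sum_{i\le j}\log N_i=o(\log M_j)=o(\log N).
\]

Now fix $m$ and let $\delta=1/32$. For large $j$, consider the polynomial $\sum_{i\le N_j}\eps_{iM_j}a_{iM_j}e(i\tau)$ in the variable $\tau=M_jt$. Its index set contains at least $16\log N_j-1$ disjoint intervals of variance at least $\delta$. Lemma \ref{lem-div}, applied to this polynomial with $L=N_j$, gives
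\[
\PP(\CC_{\delta,m}\ne\emptyset)\le C(1+1000N_j)N_j^{-2}\longrightarrow0.
\]
By \eqref{decomp}, $\CC(a)=\emptyset$ almost surely.

(b) Let $(X_n)$ be the given variables, taken independent of $(\eps_n)$. By symmetry, $(X_n)$ and $(\eps_nX_n)$ have the same law. So we may condition on $(X_n)$ and consider \eqref{series} with coefficients $a_n'=a_nX_n$. Under either hypothesis of Theorem \ref{thm-main} the sequence $a$ is bounded, and so $\sum_n|a_n|^4/(1+V_a(n))^2<\infty$. Kolmogorov's convergence criterion and Kronecker's lemma then give, almost surely,
\[
V_{a'}(N)=\big(\E|X_1|^2+o(1)\big)V_a(N)+O(1).
\]
Thus each version of (3) holds for $a'$ if and only if it holds for $a$. The implication $(1)\Longrightarrow(3)$ follows, since it needs no hypothesis on $a'$. If (3) holds, then $a_n=O(n^{-\alpha})$ for some $\alpha>0$. The moment assumption and the Borel--Cantelli lemma give $a_n'=O(n^{-\alpha/2})$ almost surely. Theorem \ref{thm-main}, applied to $a'$, now gives (2).

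\end{document}
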